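\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\sS}{\mathsf S}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\st}{\operatorname{st}}

\begin{document}

\title{The Pascal automorphism is mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Pascal automorphism, that is, the adic transformation of the Pascal graph with the symmetric Bernoulli measure, is mixing. Correlations of cylinder functions at time $M$ are $O((\log M)^{-c})$ for an absolute constant $c>0$, and need not be $o(1/\log M)$. Vershik's conjecture that this automorphism has continuous spectrum follows, as does the unboundedness of its scaled entropy. The proof rests on rigidity properties of real multiples of Pascal's triangle modulo one.
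\end{abstract}

\maketitle

\section{Introduction}
\label{s1}

We study the adic transformation $T$ of the Pascal graph with the symmetric central measure, and obtain the following results:

-- $T$ is mixing, so that its spectrum is continuous and its scaled entropy is unbounded;

-- correlations of cylinder functions decay like a negative power of the logarithm of time, and this type of decay cannot be improved;

-- the spectral measure of a typical tower of $T$ gives small mass to every sparse subset of the circle.

We first describe the background and the method.

\subsection{The Pascal automorphism}
Adic transformations were introduced by Vershik \cite{V81,V82}, who showed that every ergodic automorphism has this form. Vershik and Zatitskii \cite{VZ} realized the product of the odometer with any automorphism having a two-element generator on a single graph, by varying the central measure. Thus adic transformations in general can behave in any way. It is much harder to determine how the adic transformation of a given classical graph behaves, and the Pascal graph is the first test case.

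Let $X=\{0,1\}^{\mathbb N}$, let $\mu$ be the Bernoulli measure with probabilities $(\frac12,\frac12)$, and put
$$
T(0^i1^j10\,x')=1^j0^i01\,x',\qquad i,j\geq0 .
$$
This is the \emph{Pascal automorphism}. Its ergodicity goes back to Hajian, Ito and Kakutani \cite{HIK}. Vershik conjectured that it is weakly mixing; see \cite{V15} for the history. The connection between its eigenvalues and the distribution of $\theta\binom Nk$ modulo one was studied in \cite{PS,AP}. It is known that $T$ is totally ergodic \cite{PS,MP}, is loosely Bernoulli \cite{JR}, and has a topologically weakly mixing symbolic model \cite{MP}. Kane \cite{Ka} proved weak mixing for a modification of $T$ with spacers. To our knowledge no complete proof of weak mixing has been published, and the question of mixing (see \cite[\S4.3]{JRV}) has remained open. By contrast, primitive substitution systems, which correspond to stationary graphs, are never mixing \cite{DK}.

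\begin{theorem}
\label{t1}
The automorphism $T$ of $(X,\mu)$ is mixing. More precisely, there is an absolute constant $c>0$ such that, for any functions $f,g$ depending on finitely many coordinates,
$$
\Bigl|\int f(T^Mx)\overline{g(x)}\,d\mu-\int f\,d\mu\int\overline g\,d\mu\Bigr|\leq\frac{C(f,g)}{(\log M)^{c}},\qquad M\geq2 .
$$
\end{theorem}

The exponent cannot exceed $1$; see Remark~\ref{r1}.

\subsection{Scaled entropy}
The $\varepsilon$-entropies of the averages of an admissible metric are bounded for every $\varepsilon$ exactly when the spectrum is discrete (see \cite{VPZ} and \cite[\S1.3]{VZ}). Vershik \cite{V11} proposed to approach the spectrum of $T$ through this criterion. Here the implication is used in the other direction.

\begin{corollary}
The Pascal automorphism has no non-constant eigenfunctions. For every summable admissible metric on $(X,\mu)$ and all sufficiently small $\varepsilon$, the $\varepsilon$-entropies of its averages under $T$ are unbounded.
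\end{corollary}

\subsection{Spectral measures and binomial coefficients}
Choose a level $n$ whose typical towers are slightly taller than $M$, and cut each tower into almost $\sqrt n$ subtowers. These have nearly equal heights. Hence $T^M$ superimposes many copies of the same pair of subtowers, with slightly different offsets. Averaging over the offsets suppresses all frequencies outside a sparse set. This step is in the spirit of Adams's proof of mixing for the staircase transformation \cite{Ad}.

The main task is to show that sparse sets have small spectral measure (Theorem~\ref{t2}). The Fourier transform of a tower at a frequency $\theta$ is an average over paths. It is damped whenever the path passes vertices at which $\theta\binom Nk$ is far from an integer. We show that two frequencies at an intermediate distance from each other cannot both escape this damping along one path. Near the top of the tower this follows from a count of digits. Further down it follows from an algebraic description of the regions of Pascal's triangle in which $\theta\binom Nk$ is close to integers.

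The counts in Lemmas~\ref{l3} and~\ref{l10} are versions of the Erd\H os--Kahane argument, which was applied to spectral measures in \cite{BS}. Lemma~\ref{l1} is Gallagher's form of the large sieve \cite{Ga}. The use in Lemma~\ref{l5} of powers of a polynomial vanishing at the unitary zeros of $1+x-y$ is suggested by \cite{LSV}. Apart from standard estimates for random walks and Chebyshev's bound for primes, the proof of Theorem~\ref{t1} is self-contained.

\subsection{Plan of the paper}
In \S\,\ref{s2} we define the spectral measures of towers and the cost of a frequency along a path. Lower bounds for the cost are proved in \S\,\ref{s3} (near the top of a tower) and \S\,\ref{s4} (at lower levels). In \S\,\ref{s5} they are used to estimate spectral measures. Theorem~\ref{t1} is proved in \S\,\ref{s6}.

\section{Towers, spectral measures and the cost of a frequency}
\label{s2}

We write $e(x)=e^{2\pi ix}$, denote by $\|x\|$ the distance from $x$ to $\Z$, and denote by $|E|$ the Lebesgue measure of $E\subset\mathbb T=\mathbb R/\Z$. The logarithm $\log$ is natural. The integer $n$ is even and is always assumed to be sufficiently large. Constants $c,C$ and implied constants may depend on parameters fixed earlier and on the cylinder functions, but not on $n$, vertices, paths or frequencies. Exponents of $n$ never depend on the cylinder functions.

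\subsection{The Pascal graph and its towers}
A vertex $u=(N,k)$, $0\leq k\leq N$, has \emph{level} $|u|=N$, \emph{deviation} $d(u)=2k-N$ and \emph{height} $h(u)=\binom Nk$. For other integers $k$ we put $h(N,k)=0$. A point $x\in X$ is the path through the vertices $u_N=(N,x_1+\dots+x_N)$. We regard higher levels as lying above lower ones. The paths through $u$ form the \emph{tower} of $u$, which has measure $\mu(u)=2^{-N}h(u)$. The function
\begin{equation}
\label{eq1}
\pos_N(x)=\sum_{i=1}^N x_i\,h(i-1,\,x_1+\dots+x_i)
\end{equation}
numbers the initial segments ending at $u$ by $0,\dots,h(u)-1$. If $\pos_N(x)<h(u)-1$, then $T$ increases $\pos_N$ by one and fixes the coordinates after the $N$th. By \eqref{eq1},
\begin{equation}
\label{eq2}
\text{replacing $x_{i+1}x_{i+2}=10$ by $01$ increases $\pos_N$ by $h(u_i)$}
\end{equation}
for $i+2\leq N$. This is the Kink Lemma of \cite{MP}.

Let $\E_v$ be the expectation over a uniformly random path from the root to $v$. Read downwards from $v$, this path is a Markov chain. It moves from $u$ to a lower neighbour $u'$ with probability
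\begin{equation}
\label{eq3}
h(u')/h(u)=\tfrac12\bigl(1\pm d(u)/|u|\bigr).
\end{equation}
We also use the standard bounds
\begin{equation}
\label{eq4}
2^Ne^{-d(u)^2/N}/(N+1)\leq h(u)\leq2^N,\qquad N=|u|.
\end{equation}

\subsection{Spectral measures of towers}
Let $g$ depend on the first $n_0$ coordinates, with $|g|\leq1$. For $|v|\geq n_0$ put
$$
\phi_v^g(\theta)=\E_v\bigl[g\,e(\theta\pos_{|v|})\bigr],\qquad d\nu_v^g=h(v)\,|\phi_v^g(\theta)|^2\,d\theta .
$$
By Parseval's identity the measure $\nu_v^g$ has mass $\E_v|g|^2\leq1$.

\begin{lemma}
\label{l1}
Let $\psi(\theta)=\sum_{0\leq j<H}c_je(j\theta)$, where $|c_j|\leq1/H$. If $|E\cap I|\leq\epsilon$ for every arc $I$ of length $1/H$, then $\int_E|\psi|^2\leq14\epsilon$.
\end{lemma}

\begin{proof}
Divide $\mathbb T$ into $H$ equal arcs. On each of them $\sup_I|\psi|^2\leq H\int_I|\psi|^2+2\int_I|\psi\psi'|$. Since $\|\psi\|_2^2\leq1/H$ and $\|\psi'\|_2\leq2\pi H\|\psi\|_2$, the sum of these suprema is at most $1+4\pi$.
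\end{proof}

\subsection{Kinks and the cost}
The \emph{skeleton} of a path is the sequence of its vertices of even level. For even $i$, the path has a \emph{kink} at $u_i$ if $x_{i+1}\neq x_{i+2}$. Put $s_i(\theta)=\sin^2(\pi\theta h(u_i))$ in this case and $s_i(\theta)=0$ otherwise. Sums and products over levels are always taken over even levels.

\begin{definition}
\label{d1}
Let $m$, $\ell$ and $|u|\geq m$ be even, and consider a path ending at level $n$. Put
\begin{gather*}
q_m(\theta,u)=\E_u\min\Bigl(1,\sum_{|u|-m\leq i<|u|}s_i(\theta)\Bigr),\\
\cE_m(\theta;\ell)=\frac2m\sum_{\ell+m\leq i\leq n}q_m(\theta,u_i),\qquad
\Pi_\ell(\theta)=\prod_{\ell\leq i<n}(1-s_i(\theta))^{1/2}.
\end{gather*}
We call $\cE_m(\theta;\ell)$ the \emph{cost} of $\theta$ down to level $\ell$.
\end{definition}

The cost depends only on the skeleton at levels $\geq\ell$, and it increases as $\ell$ decreases. Given the skeleton, the orientations of the kinks are independent and equiprobable. So, by \eqref{eq2}, $\Pi_\ell(\theta)$ is the modulus of the conditional expectation of $e(\theta(\pos_n-\pos_\ell))$.

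\begin{lemma}
\label{l2}
For every vertex $v$ of level $n$,
$$
\cE_m(\theta-\theta';\ell)\leq2\cE_m(\theta;\ell)+2\cE_m(\theta';\ell),\qquad
\E_v\bigl[\Pi_\ell(\theta)^2e^{\cE_m(\theta;\ell)/2}\bigr]\leq1 .
$$
\end{lemma}

\begin{proof}
The first inequality follows from $\sin^2(a-b)\leq2\sin^2a+2\sin^2b$. Since $e^{-x}\leq1-\frac12\min(1,x)$ for $x\geq0$, we have
$$
\E_u\prod_{|u|-m\leq i<|u|}(1-s_i)\leq e^{-q_m(\theta,u)/2}.
$$
Let $\Sigma$ be the part of the sum $\sum q_m(\theta,u_i)$ in which $i$ lies in a fixed residue class modulo $m$. The corresponding ranges of $m$ levels do not overlap, so the Markov property gives $\E_v[\Pi_\ell^2e^{\Sigma/2}]\leq1$. The cost is the mean of these $m/2$ sums, and the exponential is convex.
\end{proof}

\section{The cost near the top of a tower}
\label{s3}

\subsection{Generic vertices}
Put $P=\lfloor\frac1{10}\log_4n\rfloor$ and $K=\beta\log n$, and let
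$$
\Xi=\Bigl\{\xi\in[1,20]\colon\sum_{0\leq p<P}\|4^p\xi\|^2\leq200K\Bigr\}.
$$
If $\|4^p\xi\|<1/16$, then the base-$4$ digits of $\xi$ in places $p+1$ and $p+2$ coincide. Hence the first $P$ digits of any $\xi\in\Xi$ change at most $51200K$ times. We fix the absolute constant $\beta\in(0,\frac1{10})$ so small that $\Xi$ is covered by $n^{0.01}$ intervals of length $4^{-P}$.

\begin{definition}
\label{d2}
Let $|v|=n$ and $\rho=2|d(v)|/n$. The vertex $v$ is \emph{generic} if
$$
n^{0.45}\leq|d(v)|\leq\tfrac14\sqrt n\log n
$$
and the number $4^{p_0}\rho\in[1,4)$, $p_0\in\Z$, is not a quotient of two elements of~$\Xi$.
\end{definition}

\begin{lemma}
\label{l3}
The towers of the non-generic vertices of level $n$ have total measure $O(n^{-0.05})$.
\end{lemma}

\begin{proof}
The inequalities for $d(v)$ fail with probability $O(n^{-0.05})$. The quotients of elements of $\Xi$ are covered by $n^{0.02}$ intervals of length $O(n^{-0.1})$. Each of these intervals, together with one of the $O(\log n)$ possible values of $p_0$, excludes $O(n^{0.4}\log n)$ vertices. Every tower has measure at most $n^{-1/2}$.
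\end{proof}

\subsection{A lower bound for the cost}

\begin{lemma}
\label{l4}
Consider any path ending at a generic vertex $v$ of level $n$. Let $\ell$ be even, with $0.9\log_2n\leq n-\ell\leq n^{0.01}$, and let $1\leq|\eta|h(u_\ell)\leq5$. Then $\cE_4(\eta;\ell)>8K$.
\end{lemma}

\begin{proof}
Suppose not, so that $\sum_{\ell+4\leq i\leq n}q_4(\eta,u_i)\leq16K$. For $i=\ell+4+2p$ and $u_i=(i,k)$ put $w_p=(i-4,k-2)$ and $w'_p=(i-4,k-1)$. A random path going down from $u_i$ has a kink at $w_p$ with probability $\frac14+o(1)$, and at $w_p'$ with probability $\frac18+o(1)$. Since $\sin^2\pi x\geq4\|x\|^2$,
$$
\|\eta h(w_p)\|^2+\|\eta h(w_p')\|^2\leq3q_4(\eta,u_i).
$$
Hence $\sum_p\|\eta h(w_p)\|^2\leq48K$ and $\sum_p\|\eta(h(w_p')-h(w_p))\|^2\leq96K$.

Put $\xi=|\eta|h(u_\ell)$. We have $2(p_0+P)\leq0.66\log_2n$, so $w_p$ is defined for all $0\leq p<p_0+P$. For these $p$, formula \eqref{eq3} and the identity
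\begin{equation}
\label{eq5}
h(N,k+1)-h(N,k)=h(N,k)\,\frac{N-2k-1}{k+1}
\end{equation}
give
\begin{gather*}
|\eta|h(w_p)=4^p\xi\,(1+O(n^{-0.4})),\\
|\eta|\,|h(w_p')-h(w_p)|=4^p\rho\xi\,(1+O(n^{-0.4})).
\end{gather*}
Use the first relation for $0\leq p<P$ and the second for $p_0\leq p<p_0+P$. In both cases the absolute errors are $O(n^{-0.3})$. It follows that $\xi$ and $4^{p_0}\rho\xi$ both belong to $\Xi$, contrary to genericity.
\end{proof}

\section{Multiples of Pascal's triangle modulo one}
\label{s4}

From now on $\kappa=\beta/100$, $m$ is the multiple of $4$ nearest to $n^\kappa$, and $\ell_*$ is the least even integer $\geq\sqrt n$.

\begin{definition}
\label{d3}
A vertex $u$ is \emph{central} if $|u|$ is even, $\ell_*\leq|u|\leq n$ and $|d(u)|\leq\sqrt{|u|}\log n$. A path ending at level $n$ is \emph{regular} if, for all even $i,i'$ with $\ell_*\leq i'\leq i\leq n$, the vertex $u_i$ is central and
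$$
|d(u_i)-d(u_{i'})|\leq\sqrt{i-i'}\,\log n .
$$
\end{definition}

By Hoeffding's inequality for sampling without replacement \cite{Ho}, a random path to a generic vertex is regular with probability at least $1-1/n$.

Let $u$ be central. By \eqref{eq3}, every sequence of $m$ downward steps from $u$ has probability $2^{-m}(1+o(1))$. Fix an even level $N$ with $m/4\leq|u|-N\leq m$. By the local limit theorem, each vertex $w$ of this level with $|d(w)-d(u)|\leq20\sqrt m$ is a kink with probability at least $c/\sqrt m$. These events are disjoint, so
\begin{equation}
\label{eq6}
q_m(\eta,u)\geq\frac c{\sqrt m}\sum_{\substack{|w|=N\\|d(w)-d(u)|\leq20\sqrt m}}\|\eta h(w)\|^2 .
\end{equation}

\subsection{Small cost forces rational structure}

\begin{lemma}
\label{l5}
Let $u$ be central and $q_m(\eta,u)\leq1/m$. Then there is a real number $r$ such that
$$
rh(w)\in\Z,\qquad|\eta-r|\,h(w)\leq m^{-1/5}
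$$
for all vertices $w$ of level $|u|-m/2$ with $|d(w)-d(u)|\leq2\sqrt m$.
\end{lemma}

\begin{proof}
An array $A(N,k)$ satisfies the \emph{Pascal rule} if $A(N+1,k)=A(N,k)+A(N,k-1)$. Define
\begin{gather*}
(\sS A)(N,k)=A(N,k-1),\qquad Q=1+\sS+\sS^2,\\
(DA)(N,k)=kA(N,k)-(N+1-k)A(N,k-1).
\end{gather*}
Direct computation shows that $D$ preserves the Pascal rule and that $Dh=0$.

Let $(N_0,k_0)$ be the vertex with level $|u|-m/2$ and deviation $d(u)$, and put $\Lambda=6\sqrt m$. By \eqref{eq6} on even levels and the Pascal rule on odd levels, in the box $|N-N_0|,|k-k_0|\leq\Lambda$ we have
$$
\eta h=Z+\varepsilon,\qquad Z\text{ integer-valued},\qquad|\varepsilon|\leq m^{-1/5}.
$$
Because $\varepsilon$ is small, $Z$ and $\varepsilon$ both satisfy the Pascal rule in the box. So does $A=D\varepsilon=-DZ$, which is integer-valued and bounded by $n$.

\emph{Step 1: $Q^jA=0$ in a smaller box, for $j=\lceil5/\kappa\rceil$.} Let $F=1+x-y$. On the torus $|x|=|y|=1$ we have $|F|\leq3$ and
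$$
|1+x+x^2|=\bigl||1+x|^2-1\bigr|\leq3|F|.
$$
For $p=\lfloor\Lambda/10\rfloor$ consider the Laurent polynomial
$$
G=(1+x+x^2)^j\bigl(1-\tfrac19F(x,y)F(x^{-1},y^{-1})\bigr)^p .
$$
It is $O(p^{-j/2})$ on the torus and has $O(p^2)$ terms. Hence the sum of the moduli of its coefficients is $O(p^{2-j/2})=o(1/n)$. Let $x$ act as $\sS$ and $y$ as the shift $N\mapsto N+1$. Then $F$ annihilates $A$, so $Q^jA=GA$ for $|N-N_0|,|k-k_0|\leq0.8\Lambda$. This is an integer of modulus less than $1$, so it vanishes.

\emph{Step 2: arrays annihilated by powers of $Q$.} Let $V_j$ be the group of integer arrays on $\Z^2$ that satisfy the Pascal rule and are annihilated by $Q^j$. On integer sequences annihilated by $Q^j$, both $\sS$ and $1+\sS$ are invertible, since $\sS(1+\sS)=Q-1$. So an element of $V_j$ is given by $2j$ arbitrary consecutive entries of one row. In particular $V_j\cong\Z^{2j}$. Extending $A$ from the row $N_0$, we see that it agrees with some $\widetilde A\in V_j$ on the rectangle
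$$
\mathcal R=\{N_0\leq N\leq N_0+\Lambda/4,\ |k-k_0|\leq\Lambda/2\}.
$$

Let $\zeta$ range over the two primitive cube roots of unity. For a rational function $\Phi$ with poles of order at most $j$ at these points, put
$$
E_\Phi(N,k)=\sum_\zeta\operatorname{Res}_{x=\zeta}(1+x)^Nx^{-k-1}\Phi(x).
$$
This identifies $V_j\otimes\mathbb C$ with the $2j$-dimensional space of principal parts. Integration by parts gives $DE_\Phi=E_{x(1+x)\Phi'}$. Thus $D$ raises the order of each pole by exactly one. It follows that $DV_{j-1}\oplus V_1$ is a subgroup of $V_j$ of finite index $C_0$, depending only on $j$. Write
$$
C_0\widetilde A=DB+A_0,\qquad B\in V_{j-1},\quad A_0\in V_1 .
$$
Since $|\zeta|=|1+\zeta|=1$, translation by $(N,k)$ acts on $V_j$ with norm $O((1+|N|+|k|)^j)$. Therefore the entries of $\widetilde A$ near the origin are $O(n^{j+1})$. The array $A_0$ depends linearly on $\widetilde A$ and has period $6$ in each variable. So all its entries are $O(n^{j+1})$.

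\emph{Step 3: $A_0=0$.} On $\mathcal R$ we have $A_0=-D(C_0Z+B)$. By the definition of $D$, the number $A_0(N,k)$ is therefore divisible by every common divisor of $k$ and $N+1$. Let $\mathfrak p$ be a prime with $5\leq\mathfrak p\leq\Lambda/30$. The points of $\mathcal R$ with $\mathfrak p\mid k$ and $\mathfrak p\mid N+1$ represent all pairs of residues modulo $6$. Hence $\mathfrak p$ divides every entry of $A_0$. The product of these primes is at least $e^{c\Lambda}$, so $A_0=0$.

\emph{Step 4: the number $r$.} Now $D(C_0\varepsilon-B)=0$ on $\mathcal R$. On the row $N_0$ of $\mathcal R$ this first-order recurrence gives $C_0\varepsilon-B=\eta'h$ for some real $\eta'$. Apply $Q^j$, and note that $Q^jB=0$ and $Q^jh\geq h$. We obtain $|\eta'|h\leq C_03^jm^{-1/5}$ for $|k-k_0|\leq\Lambda/4$. On this segment the integers $B(N_0,k)$ are thus $o(1)$, and so they vanish. Hence $\varepsilon=\eta'h/C_0$ there, and $r=\eta-\eta'/C_0$ has the required properties.
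\end{proof}

\subsection{The base of a triangle of zeros}

\begin{lemma}
\label{l6}
There is an absolute constant $c_*\in(0,1)$ with the following property. Let $u$ be central and $m/4\leq|u|-N\leq0.9m$. Let the segment $\Sigma=\{(N,k)\colon k_1\leq k\leq k_2\}$ contain all vertices $w$ of level $N$ with $|d(w)-d(u)|\leq\sqrt m$. Suppose that $rh$ is integral on $\Sigma$ but not on $\{(N-1,k)\colon k_1-1\leq k\leq k_2\}$, and that $|\eta-r|h\leq m^{-1/5}$ on $\Sigma$. Then $q_m(\eta,u)\geq c_*$.
\end{lemma}

\begin{proof}
Put $z(N',k)=(-1)^krh(N',k)\bmod1$. By the Pascal rule, each row of $z$ is obtained from the row below by applying $1-\sS$. Hence $z(N-1,k)$ equals a constant $\alpha\neq0$ for $k_1-1\leq k\leq k_2$. The identity $Nh(N-1,k-1)=kh(N,k)$ shows that $N\alpha=0$, so $\|\alpha\|\geq1/n$. Choose a power of two $2^p\leq n$ with $\|2^p\alpha\|\geq1/4$.

Choose $j\in\{\lceil5/\kappa\rceil,\lceil5/\kappa\rceil+1\}$ so that $N'=N-1-j$ is even. Factor $2^p=t_1\cdots t_j$ into powers of two, each at most $m^{1/4}$. In the row $N'$ we have $(1-\sS)^jz=\alpha$ on $[k_1,k_2]$. Therefore
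$$
(1-\sS^{t_1})\cdots(1-\sS^{t_j})\,z(N',k)=2^p\alpha\qquad\text{for }k_1+jm^{1/4}\leq k\leq k_2 .
$$
For each such $k$, one of the $2^j$ entries on the left has $\|z\|\geq2^{-j-2}$. Consequently at least $2^{-j-1}\sqrt m$ vertices $w$ of level $N'$ with $|d(w)-d(u)|\leq\sqrt m$ satisfy $\|rh(w)\|\geq2^{-j-2}$. Each of them is joined to $\Sigma$ by an upward path, so $|\eta-r|h(w)\leq m^{-1/5}$. Now apply \eqref{eq6}.
\end{proof}

\begin{lemma}
\label{l7}
Let $r\neq0$ and $p\geq1$. If $rh(a,k)\in\Z$ for $p+2$ consecutive values of $k$ in $[0,a]$, then $|r|\geq2^{-a}(a/4p)^{p/2}$.
\end{lemma}

\begin{proof}
Let $F=(1-x)^p(1+x)^a=\sum F_kx^k$. Then $rF_k$ and $rF_{k+1}$ are integers for some $k\in[0,a]$. The equation $(1-x^2)F'=((a-p)-(a+p)x)F$ gives
$$
(a+p-i+1)F_{i-1}=(a-p)F_i-(i+1)F_{i+1}.
$$
So $F_k=F_{k+1}=0$ would imply $F_0=0$, which is false. Finally, every coefficient of $F$ is bounded in modulus by
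$$
\max_{|x|=1}|F|=2^{a+p}\max_t|\sin t|^p|\cos t|^a\leq2^a(4p/a)^{p/2}.\qedhere
$$
\end{proof}

\subsection{The cost of an interval of levels}

\begin{lemma}
\label{l8}
Consider a regular path. Let $0<|\eta|\leq\frac12$ and $\lambda=\log_2(1/|\eta|)$. Let $a,b$ be integers with $\max(\lambda,\ell_*)\leq a$ and $a+m^3\leq b\leq n$. Suppose that one of the following conditions holds:

{\rm 1)} $b\geq4a$;

{\rm 2)} $p\log_2(a/4p)>2(a-\lambda+1)$ for $p=\lfloor(b-a)/4\rfloor$.

\noindent Then $\frac2m\sum_{a\leq i\leq b}q_m(\eta,u_i)\geq c_*/5$.
\end{lemma}

\begin{proof}
If $q_m(\eta,u_i)>1/m$ for all even $i$ in the top quarter of $[a,b]$, the left-hand side exceeds $1$. Otherwise fix such an $i$ with $q_m(\eta,u_i)\leq1/m$, and put $N_0=i-m/2$. Lemma~\ref{l5} gives a number $r$ and a segment $\{(N_0,k)\colon k_1\leq k\leq k_2\}$. At its middle $h\geq2^{i-m}\geq2^{\lambda+1}$ by \eqref{eq4}, so $|\eta-r|\leq|\eta|/2$. Thus $r\notin\Z$ and $|r|\leq2^{1-\lambda}$.

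For $N\leq N_0$ put
$$
\Sigma_N=\{(N,k)\colon k_1-(N_0-N)\leq k\leq k_2\}.
$$
This segment contains all vertices $w$ of level $N$ with $|d(w)-d(u_i)|\leq\sqrt m+N_0-N$. The bound $|\eta-r|h\leq m^{-1/5}$ holds on it, because heights increase along upward paths.

We claim that $rh$ is not integral on $\Sigma_a$. Suppose that it is. The segment $\Sigma_a$ meets the range $0\leq k\leq a$. It contains neither end of this range, since $h=1$ there and $r\notin\Z$. So it lies inside the range. It has more than $N_0-a\geq(b-a)/2$ entries. Under condition 1) this is impossible, since $(b-a)/2>a$. Under condition 2) it contradicts Lemma~\ref{l7} and the bound $|r|\leq2^{1-\lambda}$.

Hence there is an $N\in(a,N_0]$ such that $rh$ is integral on $\Sigma_N$ but not on $\Sigma_{N-1}$. If $N\geq i-0.9m$, then Lemma~\ref{l6} gives $q_m(\eta,u_i)\geq c_*>1/m$, a contradiction. So $N_0-N>0.4m$. For every even $i'\in[N+m/4,N+m/2]$, regularity gives
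$$
|d(u_{i'})-d(u_i)|\leq\sqrt{i-N}\,\log n\leq N_0-N .
$$
Lemma~\ref{l6} therefore applies to $u_{i'}$ and $\Sigma_N$, and $q_m(\eta,u_{i'})\geq c_*$. There are at least $m/9$ such levels $i'$, all in $[a,b]$.
\end{proof}

\section{Spectral measures of sparse sets}
\label{s5}

\begin{theorem}
\label{t2}
There is an absolute constant $\gamma\in(0,1)$ with the following property. Let $g$ be a cylinder function with $|g|\leq1$ and $\int g\,d\mu=0$. Let $v$ be a generic vertex of a sufficiently large even level $n$, and put $H=h(v)$. If a Borel set $S\subset\mathbb T$ satisfies
\begin{equation}
\label{eq7}
|S\cap I|\leq n^\gamma/H\quad\text{for every arc $I$ of length }n/H,
\end{equation}
then $\nu_v^g(S)\leq n^{-\gamma}$.
\end{theorem}

\subsection{Separation of frequencies of small cost}
Put $\cE=\frac12(\cE_4+\cE_m)$. Both inequalities of Lemma~\ref{l2} hold for $\cE$, the second by convexity.

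Define even levels $n=\ell_0>\ell_1>\dots>\ell_J=\ell_*$ by $\ell_{j+1}=\max(\ell_*,\,\ell_j-2\lceil y_j/2\rceil)$, where
$$
y_j=\begin{cases}2&\text{if }n-\ell_j\leq n^{10\kappa},\\ n^{-3\kappa}\min(\ell_j,\,n-\ell_j)&\text{otherwise.}\end{cases}
$$
Then $J\leq\frac12n^{10\kappa}+O(n^{3\kappa}\log n)\leq n^{\beta/10}$.

\begin{lemma}
\label{l9}
For every regular path ending at a generic vertex $v$ the following assertions hold, with $H=h(v)$.

{\rm 1)} If $1\leq j\leq J$ and $n/H\leq|\eta|\leq1/h(u_{\ell_j})$, then $\cE(\eta;\ell_{j-1})>4K$.

{\rm 2)} If $2^{-2\ell_*}\leq|\theta|\leq\frac12$, then $\cE(\theta;\ell_*)\geq c_1\log n$, where $c_1>0$ is an absolute constant.
\end{lemma}

\begin{proof}
1) By the monotonicity of the cost we may take $j$ minimal. Writing $\ell=\ell_{j-1}$, we then have $1/h(u_\ell)<|\eta|\leq1/h(u_{\ell_j})$.

Suppose first that $n-\ell\leq n^{10\kappa}$. Then $\ell_j=\ell-2$, and \eqref{eq3} gives $1<|\eta|h(u_\ell)\leq5$. Hence $H/h(u_\ell)\geq n/5$, and so $n-\ell\geq0.9\log_2n$. Lemma~\ref{l4} gives $\cE_4(\eta;\ell)>8K$.

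Otherwise put $y=y_{j-1}\geq n^{7\kappa}$. By \eqref{eq4}, $\lambda=\log_2(1/|\eta|)$ satisfies $\ell-2y\leq\lambda\leq\ell$. Consider intervals $[a,b]$ with
$$
y\leq a-\ell\leq n^\kappa y,\qquad b-a=\bigl\lceil(a-\ell)/\sqrt{\log n}\,\bigr\rceil .
$$
They lie in $[\ell+m,n]$ and have length at least $m^3$. For $p=\lfloor(b-a)/4\rfloor$ we have $a/4p\geq\ell/(n^\kappa y)\geq n^{2\kappa}$. Therefore
$$
p\log_2(a/4p)\geq c\,(a-\ell)\sqrt{\log n},\qquad\text{while}\quad a-\lambda\leq3(a-\ell).
$$
So condition 2) of Lemma~\ref{l8} holds. One can choose $\frac\kappa2(\log n)^{3/2}$ disjoint intervals of this kind. Hence $\cE_m(\eta;\ell)\geq c(\log n)^{3/2}>8K$.

2) Apply Lemma~\ref{l8}, with condition 1), to the disjoint intervals $[a,4a]$, where $a=3\cdot5^p\ell_*\leq n/4$ and $p=0,1,\dots$. There are at least $\frac14\log_5n$ of them.
\end{proof}

\subsection{Proof of Theorem~\ref{t2}}
Let $g'$ be equal to $g$ on regular paths and to $0$ on the others, and put $\phi'(\theta)=\E_v[g'e(\theta\pos_n)]$. By Parseval's identity,
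\begin{equation}
\label{eq8}
H\int|\phi_v^g-\phi'|^2\leq1/n .
\end{equation}
For a given $\theta$ and a given path, let $\tau$ be the least $j$ with $\cE(\theta;\ell_j)>K$. Put $\tau=J+1$ if there is no such $j$. Then $\tau\geq1$ and
$$
\phi'=\sum_{j=1}^{J+1}a_j,\qquad a_j(\theta)=\E_v\bigl[\mathbf1_{\tau=j}\,g'\,e(\theta\pos_n)\bigr].
$$

For $1\leq j\leq J$ let $\psi_j(\theta)$ be the conditional expectation of $g'e(\theta\pos_{\ell_j})$, given the skeleton at levels $\geq\ell_j$. It has the form considered in Lemma~\ref{l1}, with $h(u_{\ell_j})$ terms. It vanishes unless this part of the skeleton belongs to a regular path.

Fix such a part of a skeleton, and put
$$
S_j=\{\theta\in S\colon\cE(\theta;\ell_{j-1})\leq K\}.
$$
If $\theta,\theta'\in S_j$, then $\cE(\theta-\theta';\ell_{j-1})\leq4K$ by Lemma~\ref{l2}. By Lemma~\ref{l9}, two points of $S_j$ lying in one arc $I$ of length $1/h(u_{\ell_j})$ are at distance less than $n/H$. So \eqref{eq7} and Lemma~\ref{l1} give
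\begin{equation}
\label{eq9}
|S_j\cap I|\leq n^\gamma/H,\qquad H\int_{S_j}|\psi_j|^2\leq14n^\gamma .
\end{equation}

Let $j\leq J$. The event $\{\tau=j\}$ depends only on the skeleton at levels $\geq\ell_j$. Averaging over the kinks at these levels, we get $|a_j|\leq\E_v[\mathbf1_{\tau=j}\Pi_{\ell_j}|\psi_j|]$. For $\theta\in S$ the Cauchy--Schwarz inequality gives
$$
|a_j(\theta)|^2\leq\E_v\bigl[\mathbf1_{\cE(\theta;\ell_j)>K}\,\Pi_{\ell_j}^2\bigr]\;\E_v\bigl[\mathbf1_{\theta\in S_j}|\psi_j(\theta)|^2\bigr].
$$
By Lemma~\ref{l2}, the first factor is at most $e^{-K/2}=n^{-\beta/2}$. Integrating over $S$ and using \eqref{eq9}, we obtain
\begin{equation}
\label{eq10}
H\int_S|a_j|^2\leq14n^{\gamma-\beta/2},\qquad1\leq j\leq J .
\end{equation}

It remains to consider $a_{J+1}$. Regularity is determined by the skeleton at levels $\geq\ell_J=\ell_*$. The same argument gives, for $\theta\in S$,
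$$
|a_{J+1}(\theta)|^2\leq\E_v\bigl[\mathbf1_{\rm regular}\,\Pi_{\ell_*}^2\bigr]\;\E_v\bigl[\mathbf1_{\theta\in S_J}|\psi_J(\theta)|^2\bigr].
$$
Identify $\mathbb T$ with $[-\frac12,\frac12)$. For $|\theta|\geq2^{-2\ell_*}$ the first factor is at most $n^{-c_1/2}$, by Lemmas~\ref{l2} and~\ref{l9}.

Now let $|\theta|<2^{-2\ell_*}$. On a regular path $\psi_J=\phi_u^g$, where $u=u_{\ell_*}$ is central. Under $\E_u$, each word in the first $n_0$ coordinates has probability $2^{-n_0}(1+O(n^{-1/5}))$. Since $g$ has mean zero,
$$
|\psi_J(\theta)|\leq|\E_ug|+2\pi|\theta|h(u)=O(n^{-1/5}).
$$
These $\theta$ lie in a single arc of length $1/h(u)$. Using both parts of \eqref{eq9}, we conclude that
\begin{equation}
\label{eq11}
H\int_S|a_{J+1}|^2\leq14n^{\gamma-c_1/2}+O(n^{\gamma-2/5}).
\end{equation}

By \eqref{eq8}, \eqref{eq10}, \eqref{eq11} and the triangle inequality in $L^2(S)$,
$$
\nu_v^g(S)^{1/2}\leq n^{-1/2}+Cn^{\gamma/2}\bigl(n^{\beta/10-\beta/4}+n^{-c_1/4}+n^{-1/5}\bigr).
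$$
For $\gamma=\frac1{10}\min(\beta,c_1)$ and large $n$ this is at most $n^{-\gamma/2}$. \qed

\section{Decay of correlations}
\label{s6}

Let $\gamma$ be the constant in Theorem~\ref{t2}. Fix a multiple $L$ of $40$ so large that
$$
2^{\gamma L/8}\geq12,\qquad(1-6/256)^{L/40}\leq\gamma/400 .
$$
Put $R=2^L$ and $\sigma=\gamma/(8R^4\log R)$.

\subsection{A source of sparse sets}
In this section $J=\lfloor\log_Rn\rfloor$. For a given $H\geq n$, we call the intervals $[R^{j-1}H/n,\,R^jH/n)$, $1\leq j\leq J$, the \emph{cells}.

\begin{lemma}
\label{l10}
Suppose that a finite family $\Omega$ of non-negative integers meets all but at most $\gamma J/4$ cells. Then the set
$$
S=\Bigl\{\theta\colon\sum_{\omega\in\Omega}\|\theta\omega\|^2\leq\sigma\log n\Bigr\}
$$
satisfies $|S\cap I|\leq R^2n^{\gamma/2}/H$ for every arc $I$ of length $n/H$.
\end{lemma}

\begin{proof}
Subdivide $I$ into $R$ equal arcs, and repeat this $J$ times. The arcs of generation $j$ have length $R^{-j}n/H$. Choose $\omega_j\in\Omega$ in the $j$th cell whenever possible. Call $j\in\{1,\dots,J-1\}$ \emph{tight} for $\theta$ if $\omega_j$ exists and $\|\theta\omega_j\|\leq R^{-2}$.

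The product of $\omega_j$ and the length of an arc of generation $j$ lies in $[1/R,1)$. So inside such an arc the condition $\|\theta\omega_j\|\leq R^{-2}$ defines at most two arcs, each of relative length at most $2/R$. They meet at most $6$ arcs of the next generation.

For $\theta\in S$, at most $B=1+\gamma J/4+R^4\sigma\log n$ of the indices $0,\dots,J-1$ are not tight. There are at most $2^J$ choices for the set of tight indices. Hence $S\cap I$ is covered by $12^JR^B\leq Rn^{\gamma/2}$ arcs of generation $J$, each of length at most $R/H$.
\end{proof}

\subsection{Rich pairs of words}
Let $t$ be a multiple of $L$. We identify an integer $0\leq a<2^t$ with its $t$ binary digits. Divide the digit places into \emph{blocks} of length $4$ and also into \emph{stretches} of length $L/10$. Consider a pair $(a,a')$.

A block is \emph{active} if $a$ and $a'$ have the same word in it and this word contains exactly two ones. For $0\leq N\leq t$, let $y_N$ be the number of ones among the leading $t-N$ digits of $a'$, minus the same number for $a$. A stretch is \emph{good} if it contains an active block and $|y_N|\geq L$ throughout the stretch, ends included. The pair is \emph{rich} if the proportion of good stretches is at least $1-\gamma/100$.

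\begin{lemma}
\label{l11}
The proportion of pairs that are not rich is $O(e^{-c_2t})$, where $c_2>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $a,a'$ be independent and uniform. The blocks are active independently, with probability $6/256$. So, outside an exponentially small probability, at most a fraction $\gamma/200$ of the stretches contain no active block.

The sequence $y_t=0,y_{t-1},\dots,y_0$ is a lazy simple random walk. From any starting point, its expected number of visits to $(-L,L)$ in $t_1$ steps is $O(L\sqrt{t_1})$. Divide time into intervals of a large constant length $t_1$ and apply the Azuma--Hoeffding inequality. Outside an exponentially small probability, there are at most $\gamma t/(100L)$ visits. Each visit affects at most two of the $10t/L$ stretches.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}
Cylinder functions are dense in $L^2$, so it suffices to prove the quantitative assertion. We may assume that $|f|,|g|\leq1$, that $\int g\,d\mu=0$, and that $M$ is large. Put $\delta=\min(\gamma/100,c_2/10)$. Choose an even $n$ with
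$$
M\leq2^nn^{-1/2-\delta}<4M,
$$
and let $t$ be the largest multiple of $L$ with $2^t\leq n^{1/2-\delta}$. Note that $n\sim\log_2M$.

\emph{Step 1: overlaps of subtowers.} Call a vertex $v$ of level $n$, with deviation $d$, \emph{admissible} if
$$
n^{1/2-\delta}\leq|d|\leq\sqrt{\delta n\log n},\qquad|d^2-n|\geq n^{1-\delta}.
$$
The other towers have total measure $O(n^{-\delta/2})$. For admissible $v$, Stirling's formula shows that $s(v)=M/h(v)$ lies between $cn^{-\delta}$ and $Cn^{-\delta/2}$. In particular, $T^M$ shifts the tower of $v$ inside itself, except on a fraction $O(n^{-\delta/2})$ of it.

The tower of $v$ consists of $2^t$ consecutive subtowers. They are indexed, in increasing order, by the integers $a$ with binary digits $x_n,\dots,x_{n-t+1}$, where $x_n$ is the leading digit. Let $u(a)$ be the vertex of level $n-t$ on the corresponding path, and let $\st(a)=\pos_n-\pos_{n-t}$ be the position at which the subtower starts. By \eqref{eq3},
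\begin{equation}
\label{eq12}
\begin{gathered}
h(u(a))=2^{-t}h(v)\bigl(1+O(n^{-1/2}\log^2n)\bigr),\\
\st(a)=2^{-t}h(v)\,(a+o(1)).
\end{gathered}
\end{equation}
So the subtower $a$, shifted by $M$, can meet the subtower $a'$ only if
\begin{equation}
\label{eq13}
|a'-a-2^ts(v)|<2 .
\end{equation}
Put $u=u(a)$, $u'=u(a')$ and $z=M+\st(a)-\st(a')$. The sum of $f(T^Mx)\overline{g(x)}$ over the positions in this overlap is
$$
\Gamma(v,a,a')=h(u)h(u')\int_{\mathbb T}\phi^f_{u'}(\theta)\,\overline{\phi^g_u(\theta)}\,e(-z\theta)\,d\theta .
$$
Thus
\begin{equation}
\label{eq14}
\int f(T^Mx)\overline{g(x)}\,d\mu=2^{-n}\sum\Gamma(v,a,a')+O(n^{-\delta/2}),
\end{equation}
where the sum is over the triples with admissible $v$ that satisfy \eqref{eq13}. Give each triple the \emph{weight} $2^{-t}\mu(v)$. The total weight is at most $4$. By \eqref{eq12}, $2^{-n}|\Gamma|$ is at most twice the weight.

\emph{Step 2: exceptional triples.} By \eqref{eq12} and Lemma~\ref{l3}, the triples for which $u(a)$ is not generic have total weight $O(n^{-0.05})$.

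On either side of the centre of level $n$, the function $s(v)$ is monotone. By \eqref{eq5}, the values of $2^ts(v)$ at admissible vertices on one side differ from one another by at least $cn^{-3\delta}$. So a given difference $a'-a$ satisfies \eqref{eq13} for $O(n^{3\delta})$ vertices $v$. Their towers have total measure $O(n^{3\delta-1/2})=O(n^{2\delta}2^{-t})$. By Lemma~\ref{l11}, the triples with a non-rich pair $(a,a')$ therefore have total weight $O(n^{2\delta}e^{-c_2t})=O(n^{-\delta})$.

\emph{Step 3: averaging over active blocks.} Call two triples equivalent if they have the same $v$ and one is obtained from the other as follows: in each active block, replace the common word of $a$ and $a'$ by any word with two ones. This operation preserves $a'-a$, the set of active blocks, the numbers $y_N$, and the vertices of both paths at the ends of all blocks. In particular it preserves $u$, $u'$ and richness.

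Fix a class of rich triples with generic $u$. Let $\chi(\theta)$ be the modulus of the mean of $e(z\theta)$ over the class. By the Cauchy--Schwarz inequality, the mean of $\Gamma$ over the class has modulus at most
\begin{equation}
\label{eq15}
\sqrt{h(u)h(u')}\,\Bigl(\int\chi^2\,d\nu^g_u\Bigr)^{1/2}.
\end{equation}

By \eqref{eq1}, $z$ is a constant plus a sum of independent contributions from the active blocks, each with six equiprobable choices. Consider an active block starting at level $N'=n-t+N$. Let the two paths pass through $(N',k)$ and $(N',k')$, so that $k-k'=y_N$. By \eqref{eq2}, the replacements $0101\to0011$ and $1100\to1010$ (written from the lowest digit upwards) change $z$ by
\begin{gather*}
\omega_1=h(N'+1,k)-h(N'+1,k'),\\
\widetilde\omega_1=h(N'+1,k+1)-h(N'+1,k'+1),
\end{gather*}
respectively. Put $\omega_2=\widetilde\omega_1-\omega_1$. The factor of $\chi^2$ that corresponds to this block is at most
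$$
1-\tfrac19\bigl(\sin^2\pi\theta\omega_1+\sin^2\pi\theta\widetilde\omega_1\bigr)\leq1-\tfrac17\bigl(\|\theta\omega_1\|^2+\|\theta\omega_2\|^2\bigr).
$$
Let $\Omega$ be the family of the numbers $|\omega_1|,|\omega_2|$ for all active blocks, and define $S$ as in Lemma~\ref{l10}. Then
\begin{equation}
\label{eq16}
\chi^2\leq n^{-\sigma/7}\quad\text{outside }S .
\end{equation}

\emph{Step 4: the set $S$ is sparse.} Put $H=h(u)$, $\rho_1=2|d|/n$ and $\rho_2=4|d^2-n|/n^2$. The number $\omega_1$ is, up to sign, a sum of $|y_N|$ consecutive first differences in one row of Pascal's triangle. Similarly, $\omega_2$ is a sum of second differences. First differences are given by \eqref{eq5}. The second difference at $(N'',k'')$ equals
$$
h(N'',k'')\,\frac{(N''-2k''-2)^2-N''-2}{(k''+1)(k''+2)} .
$$
All the vertices involved are within $O(\log n)$ of the admissible vertex $v$. Hence
\begin{equation}
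\label{eq17}
|\omega_i|=(1+o(1))\,2^{N+1}|y_N|\,\rho_iH,\qquad i=1,2 .
\end{equation}

Use the coordinate $\log_2(\omega/H)$. In it the cells are consecutive intervals of length $L$ in $[-\log_2n,0]$. The function
$$
\Psi(N)=N+1+\log_2\max(|y_N|,L),\qquad0\leq N\leq t,
$$
has increments between $\frac12$ and $\frac32$. Also $\Psi(0)=O(\log\log n)$ and $\Psi(t)\geq t$. By admissibility,
$$
n^{-1/2-\delta}\leq\rho_1\leq n^{-1/2}\log n,\qquad n^{-1-\delta}\leq\rho_2\leq4n^{-1}\log n .
$$
So the two intervals $\log_2\rho_i+[\Psi(0),\Psi(t)]$ cover $[-\log_2n,0]$, except for at most three gaps of total length at most $5\delta\log_2n$. Thus all but $5\delta J+O(1)$ cells lie inside one of these two intervals.

Take a cell inside the $i$th interval. The integers $N$ for which $\log_2\rho_i+\Psi(N)$ lies in the middle half of the cell form an interval containing a whole stretch. If that stretch is good, then by \eqref{eq17} the cell meets $\Omega$. Each stretch serves at most two cells. Since the pair is rich, at most $\frac\gamma{100}\cdot\frac{10t}L\leq\frac\gamma{20}(J+1)$ stretches are not good. The number of cells missing $\Omega$ is therefore at most
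$$
\gamma J/10+5\delta J+O(1)\leq\gamma J/4 .
$$
By Lemma~\ref{l10}, the set $S$ satisfies the hypothesis of Theorem~\ref{t2} for the generic vertex $u$, whose level $n-t$ is even. Hence $\nu_u^g(S)\leq(n-t)^{-\gamma}$.

Together with \eqref{eq16}, this gives $\int\chi^2\,d\nu_u^g=O(n^{-\gamma}+n^{-\sigma/7})$. By \eqref{eq12} and \eqref{eq15}, the contribution of the class to \eqref{eq14} is its total weight times $O(n^{-\gamma/2}+n^{-\sigma/14})$. Summing over the classes and adding the exceptional triples of Step 2, we find that \eqref{eq14} is $O(n^{-c})$ with $c=\min(\delta/2,\sigma/14)$. Since $n\sim\log_2M$, the theorem is proved. \qed

\begin{remark}
\label{r1}
The correlations of $g(x)=2x_1-1$ are not $o(1/\log M)$. This reflects the large deviations of ergodic sums described in \cite{JRV}. Indeed, let $A_N=\frac1N\sum_{i<N}g\circ T^i$ and $n=\lceil2\log_2N\rceil$. On a tower of level $n$ with $|d(v)|\leq\sqrt n$, the mean of $A_N$ is $d(v)/n+O(\sqrt n/N)$. Hence $\|A_N\|_2^2\geq c/\log N$. Correlations of order $o(1/\log M)$ would give $\|A_N\|_2^2=o(1/\log N)$.
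\end{remark}

\section{Conclusion}
\label{s7}

1. The Pascal automorphism is a mixing transformation of zero entropy, defined without spacers and without any choice of parameters. The source of mixing is the slow variation of binomial coefficients across a level. Their first and second differences supply the averaging in \S\,\ref{s6}, and their divisibility properties prevent the spectral measures from concentrating.

2. Theorem~\ref{t1} concerns only the symmetric measure. For the other Bernoulli central measures, neighbouring subtowers no longer have nearly equal heights. Step 1 of the proof then fails, and we do not know whether $T$ is mixing for these measures.

3. The exponent $c$ given by the proof is very small. Remark~\ref{r1} shows only that it cannot exceed $1$, and its best value remains to be found.

\end{document}
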